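\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\cm}{\mathcal M}
\newcommand{\cv}{\mathcal V}
\newcommand{\cf}{\mathcal F}
\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbf S}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title[Multiplicative bounds for rough symbols]{Multiplicative bounds for pseudodifferential operators with rough symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\si(x,\xi)$ be a symbol on $\R^n$ which is only measurable in $x$. We bound the $L^2$ norm of the associated operator by the geometric mean of $\sup_x\|\si(x,\cdot)\|_{L^{q'}}$ and $\sup_x\|D^n_\xi\si(x,\cdot)\|_{L^q}$, for every $1\le q<\infty$. The case $q=2$ is equivalent to a theorem of Stefanov. At the endpoint $q=1$ we find the sharp bound on each $L^p$, $1<p<\infty$. As an application, we prove the jump inequality for partial Fourier integrals, which is the $r=2$ endpoint of the variation norm Carleson theorem.
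\end{abstract}

\maketitle

\section{Introduction}

We study the operators
$$T_\si f(x)=\int_{\R^n}\si(x,\xi)e^{2\pi i x\cdot\xi}\hat f(\xi)\,d\xi$$
when $\si$ has no regularity in $x$. Write $\si_x=\si(x,\cdot)$. Kenig and Staubach \cite{KS} treated such operators under pointwise conditions on the $\xi$ derivatives. Stefanov \cite{St} used averaged conditions instead, and proved the scale invariant estimate
\begin{equation}\label{eq:stef}
\|T_\si\|_{L^p\to L^p}\le C\sum_{l\in\Z}2^{ln/2}\sup_x\|P_l\si_x\|_{L^2},\qquad 2\le p\le\infty,
\end{equation}
where $P_l$ are the Littlewood-Paley operators in $\xi$. We shall see that the $\ell^1$ sum here cannot be replaced by any $\ell^s$ sum with $s>1$, even for bounded symbols. However, \eqref{eq:stef} uses no orthogonality between different values of $l$. It also misses the symbol $1_{\{\xi<N(x)\}}$ of the Carleson operator.

In one dimension more is known. The Carleson-Hunt theorem \cite{Ca,Hu} shows that $T_\si$ is bounded on $L^p$, $1<p<\infty$, if the $\si_x$ are uniformly bounded and of uniformly bounded variation; see \cite{Ka}. The strongest result in this direction that we know of concerns
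$$\cv^rf(x)=\sup\Big(\sum_j|1_{J_j}(D)f(x)|^r\Big)^{1/r},$$
where the supremum is over finite families of disjoint bounded intervals. Oberlin, Seeger, Tao, Thiele and Wright \cite[Theorem 1.2]{OSTTW} proved that, for $r>2$,
\begin{equation}\label{eq:osttw}
\cv^r:L^p\to L^p\quad(r'<p<\infty),\qquad \cv^r:L^{r',1}\to L^{r',\infty}.
\end{equation}
The $L^p$ bounds fail for $r=2$. If each $\si_x$ is a step function bounded by $1$ with $M$ steps, then \eqref{eq:osttw} gives $\|T_\si\|_{L^2\to L^2}\le C_\varepsilon M^{1/2+\varepsilon}$.

We prove a one-parameter family of estimates, valid in all dimensions. One member is \eqref{eq:stef} for $p=2$, and the endpoint removes the $\varepsilon$ above.

\subsection{Multiplicative estimates - statement of results}
Let $D^n$ be the vector of all $\xi$ derivatives of order $n$. For $1<q<\infty$ put
$$H_q(\si)=\sup_x\|\si_x\|_{L^{q'}},\qquad V_q(\si)=\sup_x\|D^n\si_x\|_{L^q}.$$
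For $q=1$ we allow $D^n\si_x$ to be a finite measure, and put
$$H_1(\si)=\sup_x\|\si_x\|_{L^\infty},\qquad V_1(\si)=H_1(\si)+\sup_x|D^n\si_x|(\R^n).$$
We always assume that the two quantities in question are finite.

\begin{theorem}[$L^2$ bounds]\label{theo:1}
Let $n\ge1$ and $1\le q<\infty$. For every measurable symbol,
$$\|T_\si\|_{L^2(\R^n)\to L^2(\R^n)}\le C_{n,q}\big(H_q(\si)V_q(\si)\big)^{1/2}.$$
\end{theorem}

\noindent{\bf Remark:}
\begin{enumerate}
\item The bound is scale invariant. Applying it with $q=2$ to each $P_l\si$ and summing gives \eqref{eq:stef} for $p=2$. Conversely, \eqref{eq:stef} implies the case $q=2$.
\item The case $q=1$ improves on \eqref{eq:stef} in every dimension. Let $\si=\sum_{j=1}^M\pm\varphi(2^{-Kj}\xi)$, where $\varphi$ is a bump on an annulus, $K$ is large, and the signs depend on $x$. Theorem \ref{theo:1} gives $CM^{1/2}$. The right side of \eqref{eq:stef} dominates $\|\widehat{\si_x}\|_{L^1}$, which is comparable to $M$.
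\item For $n=q=1$ the theorem contains the strong $L^2$ form of Carleson's theorem. Its proof uses neither that theorem nor \eqref{eq:osttw}.
\end{enumerate}

\begin{theorem}[$L^p$ bounds]\label{theo:2}
For $2\le p<\infty$ and $1\le q<\infty$,
\begin{equation}\label{eq:large}
\|T_\si\|_{L^p\to L^p}\le C_{n,p,q}\big(H_q(\si)V_q(\si)\big)^{1/2}.
\end{equation}
For $1<p<2$,
\begin{equation}\label{eq:small}
\|T_\si\|_{L^p\to L^p}\le C_{n,p}\,H_1(\si)^{1-1/p}V_1(\si)^{1/p}.
\end{equation}
\end{theorem}

For $n=1$, \eqref{eq:small} is deduced from \eqref{eq:osttw} by interpolation. This is the only place where \eqref{eq:osttw} is used. The next proposition shows that the results are sharp in three ways.

\begin{proposition}\label{prop:sharp}
Let $1<p<\infty$.
\begin{enumerate}
\item[(a)] For arbitrarily large $M$ there is a symbol with $H_1\sim1$, $H_qV_q\sim M$ for all $q$, and $\|T_\si\|_{L^p\to L^p}\gtrsim M^{\max(1/2,1/p)}$.
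\item[(b)] There is a bounded symbol such that $\big(2^{ln/2}\sup_x\|P_l\si_x\|_{L^2}\big)_l\in\ell^s$ for all $s>1$, but $T_\si$ is unbounded on $L^p$.
\item[(c)] For $n=q=1$, Theorem \ref{theo:1} fails if the product of the two suprema is replaced by the supremum of the product.
\end{enumerate}
\end{proposition}

In particular, the threshold condition $\sup_x\|\si_x\|_{\dot H^{n/2}}<\infty$ discussed in \cite{St} is not sufficient, even for bounded symbols.

\subsection{The method}
We estimate $T_\si T_\si^*$, as Kolmogorov, Seliverstov and Plessner did for Fourier series \cite[Chapter XIII]{Zy}. The hard case is $n=q=1$. There we use Fefferman's tiles, densities and trees \cite{Fe}, the averaging over grids of Lacey and Thiele \cite{LT}, and a model like that of \cite{OSTTW}. A direct proof of the strong $L^2$ Carleson bound was given earlier by Lie \cite{Li}.

The step which avoids any loss in $M$ is the following. We pair a tree with all tiles of the same relative density and smaller spatial scale at once. At each point, at most one of these tiles carries the central frequency of the tree. As a result we need no size lemma and no separation of trees.

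\section{Applications}

\subsection{The jump inequality for the Carleson operator}
For a Schwartz function $f$ on $\R$, let $N_\la f(x)$ be the largest number of disjoint bounded intervals $J$ with $|1_J(D)f(x)|>\la$. This counts the $\la$-jumps of the partial Fourier integrals of $f$ at $x$. Jump inequalities are the usual substitute for variational estimates at $r=2$. They are known for martingales, averages and singular integrals \cite{PX,Bo,JSW}. To our knowledge the following is new for $p\ge2$.

\begin{theorem}\label{theo:3}
Let $1<p<\infty$ and $r=\max(2,p')$. Then
$$\sup_{\la>0}\big\|\la(N_\la f)^{1/r}\big\|_{L^p(\R)}\le C_p\|f\|_{L^p(\R)}.$$
This fails for every smaller $r$.
\end{theorem}

\begin{proof}
The last claim is proved in Section \ref{sec:counter}. Let first $p=2$. By monotone convergence we may restrict $x$ to a bounded set and the endpoints of the intervals to a finite set. Call the resulting counting function $N$. Choose $\si_x=\sum_{j\le N(x)}c_j(x)1_{J_j(x)}$, with $c_j\in\{\pm1,\pm i\}$, so that $\operatorname{Re}T_\si f\ge\la N/2$. With the notation \eqref{eq:F}, Proposition \ref{prop:step} below with $w=1$ gives
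$$\la\int N\le2|\langle f,F_{\bar\si}\rangle|\lesssim\|f\|_2\Big(\int N\Big)^{1/2},$$
as required.

Let now $p\ne2$. Put $A_Mf=\sup\sum_{j\le M}|1_{J_j}(D)f|$, the supremum being over disjoint intervals with rational endpoints. By linearization and Theorem \ref{theo:2}, $A_M$ has norm $O(M^{\max(1/2,1/s)})$ on $L^s$, $1<s<\infty$. The set $E(\la,M)=\{N_\la f\ge M\}$ is contained in $\{A_Mf>\la M\}$.

Let $t=\la M^{1/2}$ if $p>2$, and $t=\la M$ if $p<2$. Fix $c>0$ so small that $p\pm c$ exceed $1$ and lie on the same side of $2$. Apply the $L^{p-c}$ bound to $f1_{\{|f|>t\}}$ and the $L^{p+c}$ bound to the rest of $f$. With $\epsilon(u)=\min(u,1/u)^c$, this yields
\begin{equation}\label{eq:level}
|E(\la,M)|\lesssim\la^{-p}M^{-p/r}\int|f|^p\,\epsilon(|f|/t).
\end{equation}
Multiply by $\la^pM^{p/r}$ and sum over $M=1,2,4,\dots$.
\end{proof}

\subsection{The weak type endpoint for the variation}
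The survey \cite{MSW} records as open whether $L^{r',1}$ can be replaced by $L^{r'}$ in \eqref{eq:osttw}. The estimate \eqref{eq:level} shows that it can.

\begin{corollary}
If $1<p<2$ and $r=p'$, then $\cv^r:L^p\to L^{p,\infty}$.
\end{corollary}

\begin{proof}
Let $\la$ and $M\ge1$ run over powers of two, and put $\kappa=\la^rM$. Then $(\cv^rf)^r\lesssim\sum_{\la,M}\kappa1_{E(\la,M)}$. Remove the sets with $\kappa>1$ and apply Chebyshev's inequality to the remaining sum. Since $\la^{-p}M^{-p/r}=\kappa^{1-p}$, \eqref{eq:level} gives
$$|\{\cv^rf>1\}|\lesssim\int|f|^p\sum_{\la,M}\min(\kappa^{1-p},\kappa^{2-p})\,\epsilon\Big(\frac{|f|}{\la M}\Big).$$
The linear map $(\log\la,\log M)\mapsto(\log\kappa,\log\la M)$ is invertible, and the summand decays exponentially in both new coordinates. So the sum is $O(1)$. Homogeneity finishes the proof.
\end{proof}

\section{Preliminaries}

\subsection{Notation}
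Fix a smooth radial function $0\le\chi\le1$ which equals $1$ on $\{|z|\le1\}$ and is supported in $\{|z|\le2\}$. Let $P_{\le l}$ be the Fourier multiplier $\chi(2^{-l}\cdot)$, acting on functions of $\xi$. Put $P_l=P_{\le l}-P_{\le l-1}$ and
$$\|\tau\|_{\dot B^n_{1,1}}=\sum_l2^{ln}\|P_l\tau\|_{1}.$$

We write $\avg{u}_I$ for the average of $u$ over $I$, and $\cm$ for the Hardy-Littlewood maximal operator. For a positive weight $w$ let $w_I=\operatorname{ess\,inf}_Iw$. Recall that $w\in A_1$ if $\avg w_I\le Kw_I$ for all cubes $I$. Implicit constants may depend on $K$. By \cite{CR}, $(\cm|g|^{3/2})^{2/3}\in A_1$ with $K=K(n)$.

\subsection{Simple symbols}
A symbol is \emph{simple} if it is a finite sum $\sum_\nu1_{E_\nu}(x)\tau_\nu(\xi)$, where the $E_\nu$ are disjoint bounded measurable sets and $\tau_\nu\in L^2\cap L^\infty$. For such a symbol define $F_\si\in L^2$ by
\begin{equation}\label{eq:F}
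\widehat{F_\si}(\xi)=\int\si(y,\xi)e^{-2\pi iy\cdot\xi}\,dy.
\end{equation}
It depends continuously on the $\tau_\nu\in L^2$, and $T_\si^*g=F_{g\bar\si}$.

It is enough to prove Theorems \ref{theo:1} and \ref{theo:2} for simple symbols with $\tau_\nu\in C_c^\infty$. To see this, let $\tau$ be a mollification of some $\si_x$. The interpolation inequality for derivatives on a ball gives
$$\|D^n(\tau\chi(\cdot/R))\|_q\lesssim\|D^n\tau\|_q+R^{-n}\|\tau\|_{L^q(|\xi|\le2R)}.$$
For $q=1$ the last term is $O(H_1)$. For $q>1$ it tends to $0$ as $R\to\infty$, because $\tau\in L^{q'}\cap L^\infty$. So for Schwartz $f$ we have $|T_\si f|\le\sup_\tau|\tau(D)f|$, where $\tau$ runs over the $C_c^\infty$ functions with $\|\tau\|_{q'}\le H_q$ and $\|D^n\tau\|_q\le CV_q$. By separability a countable family gives the same supremum. Monotone convergence and linearization complete the reduction.

\subsection{Two lemmas}

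\begin{lemma}\label{le:besov}
Let $\si$ be simple, $w\in A_1$, and $\|\si_y\|_\infty\le w(y)$. Then
$$\|F_\si\|_2^2\lesssim\int\|\si_y\|_{\dot B^n_{1,1}}w(y)\,dy.$$
\end{lemma}

\begin{proof}
We have $\|F_\si\|_2^2=\iint(\si_x\overline{\si_y})^\wedge(x-y)\,dx\,dy$. Also, with convergence in $L^1$,
$$\si_x\overline{\si_y}=\sum_l\big(P_l\si_x\,\overline{P_{\le l}\si_y}+P_{\le l-1}\si_x\,\overline{P_l\si_y}\big).$$
The Fourier transform of the first product is supported in $\{|z|\le2^{l+2}\}$ and is $O(\|P_l\si_x\|_1w(y))$. The second product is symmetric to it. Now use $\int_{|y-x|\le2^{l+2}}w(y)\,dy\lesssim2^{ln}w(x)$.
\end{proof}

\begin{lemma}\label{le:dec}
Let $\tau\in C_c^\infty(\R^n)$, $\|\tau\|_\infty\le H\le V$ and $\|D^n\tau\|_1\le V$. Then $\tau=\sum_{i\ge0}\tau^i$ in $L^2$, where $\|\tau^i\|_\infty\lesssim2^{-i}H$ and
\begin{enumerate}
\item[(a)] if $n=1$, $\tau^i$ is a step function with $O(2^iV/H)$ steps;
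\item[(b)] if $n\ge2$, $\|\tau^i\|_{\dot B^n_{1,1}}\lesssim V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), fix an interval containing the support of $\tau$. Cut it into at most $2^iV/H+1$ intervals, on each of which $\tau$ has variation at most $2^{-i}H$. Let $s_i$ be a step function which takes, on each of them, one of the values of $\tau$ there. Put $\tau^0=s_0$ and $\tau^i=s_i-s_{i-1}$. Part (b) is proved in the Appendix.
\end{proof}

\section{$L^p$ estimates for rough symbols}

In this section $\si$ is simple with $\tau_\nu\in C_c^\infty$, and $H=H_q(\si)$, $V=V_q(\si)$. The function $g$ is bounded, with bounded support.

\subsection{$L^2$ estimates: Proof of Theorem \ref{theo:1} for $q>1$}
There are smooth kernels $k_\alpha$, $|\alpha|=n$, homogeneous of degree $-n$ and with mean zero on the sphere, such that
\begin{equation}\label{eq:k}
\sum_\alpha z^\alpha k_\alpha(z)=1,\qquad z\neq0.
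\end{equation}
For $n=1$ take $1/z$. For $n\ge2$ let $m(\theta)=(\theta^\alpha)_{|\alpha|=n}$, $|\theta|=1$. Subtract from $m/|m|^2$ a smooth field $e(\theta)\perp m(\theta)$ with the same mean, and extend by homogeneity. Such a field exists. Indeed, if a vector $u$ is orthogonal to the means of all fields perpendicular to $m$, then testing with $e=u-(u\cdot m)m/|m|^2$ shows that $u$ is parallel to every $m(\theta)$. This forces $u=0$.

The kernel of $T_\si T_\si^*$ is the bounded function
$$K(x,y)=\int\si(x,\xi)\overline{\si(y,\xi)}e^{2\pi i(x-y)\cdot\xi}\,d\xi.$$
Restrict it to $|x-y|>\varepsilon$, insert \eqref{eq:k} with $z=x-y$, and integrate by parts in $\xi$. By the Leibniz rule, $\|T_\si^*g\|_2^2$ is the limit as $\varepsilon\to0$ of a fixed linear combination of the terms
$$\int\big\langle(k_\alpha1_{\{|z|>\varepsilon\}})*W_{\alpha-\beta}(\cdot,\xi),\,W_\beta(\cdot,\xi)\big\rangle\,d\xi,\qquad\beta\le\alpha,$$
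where $W_\beta(y,\xi)=g(y)e^{-2\pi iy\cdot\xi}\,\overline{D_\xi^\beta\si(y,\xi)}$.

Put $1/r_j=(1-j/n)/q'+(j/n)/q$. Then $1<r_j<\infty$ and $r_{n-j}=r_j'$. The Gagliardo-Nirenberg inequality gives
$$\|W_\beta\|_{L^2_y(L^{r_j}_\xi)}\lesssim H^{1-j/n}V^{j/n}\|g\|_2,\qquad j=|\beta|.$$
Truncated Calder\'on-Zygmund convolution operators are bounded on $L^2(\R^n;L^r)$ for $1<r<\infty$, uniformly in the truncation \cite{BCP}. By H\"older's inequality, each term is $O(HV\|g\|_2^2)$. \qed

\subsection{$L^2$ estimates: Proof of Theorem \ref{theo:1} for $q=1$}
The one-dimensional case rests on the following proposition, proved in Section \ref{sec:step}.

\begin{proposition}\label{prop:step}
Let $n=1$ and $w\in A_1$. Let $\si$ be a simple symbol of the form $\si_y=\sum_jc_j(y)1_{J_j(y)}$, where the $J_j(y)$ are finitely many disjoint bounded intervals and $|c_j(y)|\le w(y)$. Then
$$\|F_\si\|_2^2\lesssim\int v(y)w(y)\,dy,\qquad v(y)=\sum_j|c_j(y)|.$$
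\end{proposition}

Apply Lemma \ref{le:dec} to each $\tau_\nu$, obtaining $\si=\sum_i\si^i$. Let $g$ take finitely many values, and let $w=C2^{-i}H(\cm|g|^{3/2})^{2/3}$. Apply Proposition \ref{prop:step} (if $n=1$) or Lemma \ref{le:besov} (if $n\ge2$) to $g\overline{\si^i}$. We get
\begin{equation}\label{eq:piece}
\|T_{\si^i}^*g\|_2^2\lesssim2^{-i}HV\int|g|(\cm|g|^{3/2})^{2/3}\lesssim2^{-i}HV\|g\|_2^2.
\end{equation}
Take square roots and sum in $i$. \qed

\subsection{$L^p$ estimates: $2<p<\infty$}
By interpolation and duality, it suffices to show that $T_\si^*$ is of weak type $(1,1)$ with constant $C(HV)^{1/2}$.

Let $Q$ run over the Calder\'on-Zygmund cubes of $g$ at height $\la$. If $y\in Q$ and $Q$ has side $2^l$, write $\si_y=P_{\le l}\si_y+\rho_y$. The contribution of $P_{\le l}\si_y$, $y\in Q$, to $T_\si^*g$ is supported in $5Q$. By Bernstein's inequality,
$$\|\rho_y\|_{q'}\lesssim H,\qquad\|D^j\rho_y\|_q\lesssim2^{-l(n-j)}V\quad(0\le j\le n).$$
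For $y'\in Q$ define
$$g_0(y')=\la,\qquad\tilde\si(y',\xi)=\frac1{\la|Q|}\int_Q\overline{g(y)}\rho_y(\xi)e^{2\pi i(y-y')\cdot\xi}\,dy.$$
Off the cubes put $g_0=g$ and $\tilde\si=\si$. Since $|y-y'|\lesssim2^l$ and $\avg{|g|}_Q\lesssim\la$, we have $H_q(\tilde\si)\lesssim H$ and $V_q(\tilde\si)\lesssim V$. Also $\|g_0\|_2^2\lesssim\la\|g\|_1$.

Formula \eqref{eq:F} shows that $T_{\tilde\si}^*(g_01_Q)=T_\rho^*(g1_Q)$. Hence $T_\si^*g=T_{\tilde\si}^*g_0$ off $\bigcup5Q$. Theorem \ref{theo:1} and Chebyshev's inequality give
$$|\{|T_\si^*g|>(HV)^{1/2}\la\}|\lesssim\|g\|_1/\la.$$
This proves \eqref{eq:large}. \qed

\subsection{$L^p$ estimates: $1<p<2$}
Let $q=1$ and $\si=\sum\si^i$ as above. It suffices to prove
\begin{equation}\label{eq:pi}
\|T_{\si^i}\|_{L^p\to L^p}\lesssim(2^{-i}H)^{1-1/p}V^{1/p}.
\end{equation}

Let $n\ge2$. The kernel of $P_l\si^i_x$ is supported in $\{|z|\le2^{l+1}\}$ and bounded by $\|P_l\si_x^i\|_1$. So $|T_{\si^i}f|\lesssim V\cm f$, as in \cite{St}. Marcinkiewicz interpolation with \eqref{eq:piece} gives \eqref{eq:pi}.

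Let $n=1$. For each $1<s<2$, H\"older's inequality gives
$$|T_{\si^i}f|\lesssim2^{-i}H(2^iV/H)^{1/s}\,\cv^{s'}f.$$
By \eqref{eq:osttw}, $T_{\si^i}$ is of restricted weak type $(s,s)$ with constant $C(2^{-i}H)^{1-1/s}V^{1/s}$. Interpolate between two values of $s$ on either side of $p$. \qed

\section{$L^2$ estimates for step symbols}\label{sec:step}

We prove Proposition \ref{prop:step}. Write $J_j(y)=(b_j(y)-R_j(y),b_j(y)]$. The functions $c_j,b_j,R_j$ take finitely many values, and only $y$ in a bounded set occur. Let $R_0$ be the largest value of the $R_j$.

\subsection{A dyadic model}
Fix a nonnegative $\psi\in C_c^\infty(\frac18,\frac38)$. For an interval $\om=[\alpha,\alpha+|\om|)$ let $\om_-,\om_+$ be its left and right halves, and let $\psi_\om(\xi)=\psi((\xi-\alpha)/|\om|)$. The function $\kappa(u)=\int_{1/2-u}^{1-u}\psi$ is supported in $[\frac18,\frac78]$. Normalize $\psi$ so that $\int\kappa(u)\,du/u=\log2$, and put
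$$\theta(u)=\frac1{\log2}\int_u^\infty\kappa(t)\frac{dt}t\quad(u>0),\qquad\theta(u)=0\quad(u\le0).$$
Then $\theta=1$ on $(0,\frac18]$ and $\theta=0$ on $[\frac78,\infty)$. Hence, almost everywhere,
$$1_{(0,1)}(u)=\theta(u)+\theta(1-u)+\beta(u),\qquad\beta\in C_c^\infty(0,1).$$
Substituting $u=(b_j-\xi)/R_j$ splits $\si$ into three parts. Lemma \ref{le:besov} handles the $\beta$ part, and the two $\theta$ parts are symmetric under reflection. So we consider $\sum_jc_j\theta((b_j-\xi)/R_j)$.

Let $\mathcal D=\varsigma(t+\mathcal D_0)$, where $\mathcal D_0$ is the standard dyadic grid. Give $\varsigma\in[1,2)$ the distribution $d\varsigma/(\varsigma\log2)$, and let $t$ be uniform in $[0,2^L)$, where $2^L\ge R_0$. Averaging first in $t$, we find for $0<\varepsilon<R\le R_0$ that
\begin{align*}
\mathbf E\sum_{\om\in\mathcal D,\ \varepsilon\le|\om|\le R}1_{\om_+}(b)\psi_\om(\xi)&=\frac1{\log2}\int_\varepsilon^R\kappa\Big(\frac{b-\xi}u\Big)\frac{du}u\\
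&=\theta\Big(\frac{b-\xi}R\Big)-\theta\Big(\frac{b-\xi}\varepsilon\Big).
\end{align*}
The last term tends to $0$ in $L^2$ with $\varepsilon$. By Minkowski's inequality, it suffices to obtain a uniform bound for fixed $\varepsilon$ and $\mathcal D$. After a dilation we may take $\varsigma=1$.

Say that $j$ is \emph{active} at $(y,\om)$ if $b_j(y)\in\om$ and $|\om|\le R_j(y)$. At most one $j$ is active at $(y,\om)$, since the $J_j(y)$ are disjoint. Put $G_\om(y)=c_j(y)$ if $j$ is active and $b_j(y)\in\om_+$, and $G_\om(y)=0$ if there is no such $j$. We must prove
\begin{equation}\label{eq:model}
\Big\|\sum_{\om\in\mathcal D,\ \varepsilon\le|\om|\le R_0}\psi_\om(D)G_\om\Big\|_2^2\lesssim\int vw.
\end{equation}
The key property is that
\begin{equation}\label{eq:disj}
\text{for each $y$, the intervals $\om_-$ with $G_\om(y)\ne0$ are disjoint.}
\end{equation}
Indeed, if $\om$ comes from $j$, then $\om_-\subset J_j(y)$. If $\om\subsetneq\om'$ both come from $j$, then $\om\subset\om'_+$.

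\subsection{Densities and trees}
A \emph{tile} is a pair $s=(I_s,\om_s)\in\mathcal D_0\times\mathcal D$ with $|I_s||\om_s|=1$ and $\varepsilon\le|\om_s|\le R_0$. Write $s\le s'$ if $I_s\subset I_{s'}$ and $\om_s\supset\om_{s'}$. A set of tiles is \emph{convex} if it contains $s$ whenever it contains $s_1,s_2$ with $s_1\le s\le s_2$. Put
$$a_\om(y)=\max\{|c_j(y)|:b_j(y)\in\om\},\qquad\max\emptyset=0.$$
Then $|G_\om|\le a_\om\le w$, and $a_\om$ increases with $\om$.

A tile $s$ has \emph{generation} $k$ if $2^k<w_{I_s}\le2^{k+1}$. Its \emph{density} is the maximum of $\avg{a_{\om_{s'}}}_{I_{s'}}$ over all $s'\ge s$ of the same generation. Only finitely many tiles have positive density, and the others do not contribute to \eqref{eq:model}.

Let $\bS_{k,m}$ be the set of tiles of generation $k$ whose density lies in $(\ga,2\ga]$, where $\ga=2^{k-m}$. This set is convex. Since $w\in A_1$, it is empty unless $m\ge-C$. Its spatial intervals lie in $\{w>2^k\}$, up to null sets.

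\begin{lemma}\label{le:cover}
Let $\mathbf Q\subset\bS_{k,m}$ be convex, and suppose that the intervals $\om_s$, $s\in\mathbf Q$, have a common point. For $y\in E=\bigcup_{\mathbf Q}I_s$, let $s(y)$ be the smallest tile of $\mathbf Q$ with $y\in I_s$. Then
$$\int_Ea_{\om_{s(y)}}(y)\,dy\le4\ga|E|.$$
\end{lemma}

\begin{proof}
Let $\mathcal J(\mathbf Q)$ consist of the dyadic intervals $J$ which are not of the form $I_s$, $s\in\mathbf Q$, but whose parent $\hat J$ is. By convexity, such a $J$ contains no $I_s$. So these intervals partition $E$, and $I_{s(y)}=\hat J$ for $y\in J$. The integral over $J$ is at most $2\ga|\hat J|=4\ga|J|$.
\end{proof}

Enumerate the maximal tiles of $\bS_{k,m}$, and assign each tile of $\bS_{k,m}$ to the first maximal tile above it. This partitions $\bS_{k,m}$ into convex sets $\bT$, called \emph{trees}. Each has a largest element $(I_\bT,\om_\bT)$. Let $v_\bT(y)$ be the sum of $|c_j(y)|$ over those $j$ which are active at $(y,\om_s)$ for some $s\in\bT$ with $y\in I_s$.

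\begin{lemma}\label{le:count}
The trees of $\bS_{k,m}$ satisfy
$$\sum_\bT\Big(\ga|I_\bT|+\int v_\bT\Big)\lesssim\int_{\{w>2^k\}}v.$$
\end{lemma}

\begin{proof}
By maximality, $\avg{a_{\om_\bT}}_{I_\bT}>\ga$. The maximal tiles are incomparable, so for each $y$ the intervals $\om_\bT$ with $y\in I_\bT$ are disjoint. Hence $\sum_\bT a_{\om_\bT}1_{I_\bT}\le v1_{\{w>2^k\}}$, which bounds $\sum\ga|I_\bT|$.

Fix $y$ and $j$. The tiles $s\in\bS_{k,m}$ such that $y\in I_s$ and $j$ is active at $(y,\om_s)$ form a chain. Let $s_0$ be the smallest. The contributions of $j$ to the tree containing $s_0$, summed over $j$, total at most $v(y)1_{\{w>2^k\}}$.

Suppose that $j$ is counted in $v_\bT(y)$ through $s\in\bT$, and that $s_0\notin\bT$. Let $s(y)$ be the smallest tile of $\bT$ over $y$. The tiles $s_0$ and $s(y)$ are comparable, and convexity excludes $s(y)\le s_0\le s$. Thus $s_0\le s(y)\le s$, and $j$ is active at $(y,\om_{s(y)})$. There is at most one such $j$, and it contributes at most $a_{\om_{s(y)}}(y)$. By Lemma \ref{le:cover}, this has integral at most $4\ga|I_\bT|$.
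\end{proof}

\subsection{Expanding the square}
Fix $m$ and put $\delta=2^{-m}$. Let $U_\om$ be the restriction of $G_\om$ to the union of the intervals $I$ with $(I,\om)\in\bigcup_k\bS_{k,m}$. The function in \eqref{eq:model} is $\sum_{m\ge-C}F^m$, where $F^m=\sum_\om\psi_\om(D)U_\om$. So it suffices to prove
\begin{equation}\label{eq:Fm}
\|F^m\|_2^2\lesssim\delta\int vw.
\end{equation}

We first show that, for every $\xi\in\R$ and $I\in\mathcal D_0$,
\begin{equation}\label{eq:dens}
\int_I\ \sum_{\om:\ \xi\in\om_-,\ |\om||I|\ge1}|U_\om|\le8\delta\int_Iw.
\end{equation}
By \eqref{eq:disj}, the sum has at most one nonzero term at each point $y$. If that term comes from generation $k$, it is at most $a_{\om_{s(y)}}(y)$, where $s(y)$ refers to the convex set $\{s\in\bS_{k,m}:\xi\in\om_s,\ I_s\subset I\}$. By Lemma \ref{le:cover}, the left side of \eqref{eq:dens} is at most $\sum_k4\delta2^k|I\cap\{w>2^k\}|$. This proves \eqref{eq:dens}.

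Suppose that $\om\ne\om'$, $|\om|\le|\om'|$ and $\psi_\om\psi_{\om'}\not\equiv0$. Then $\om\subset\om'_-$. Therefore
$$\|F^m\|_2^2=\operatorname{Re}\sum_\om\Big\langle\psi_\om(D)U_\om,\ \psi_\om(D)U_\om+2\sum_{\om':\,\om\subset\om'_-}\psi_{\om'}(D)U_{\om'}\Big\rangle.$$
We split the first entry, and only the first, into trees.

Given a tree $\bT\subset\bS_{k,m}$, fix $\xi_\bT\in\om_\bT$. Let $\om_l\in\mathcal D$ be the interval of length $2^{-l}$ which contains $\xi_\bT$, and write $\psi_l=\psi_{\om_l}$, $U_l=U_{\om_l}$. Let $L_\pm$ be the set of $l$ with $\xi_\bT\in(\om_l)_\pm$. Put
$$E_l=\bigcup\{I_s:s\in\bT,\ |I_s|=2^l\},\qquad X_l=U_l1_{E_l}=G_{\om_l}1_{E_l}.$$
If $|I_\bT|=2^{l_0}$, then the sets $E_l$ increase up to $E_{l_0}=I_\bT$ and are empty afterwards. We obtain $\|F^m\|_2^2=\operatorname{Re}\sum_k\sum_{\bT\subset\bS_{k,m}}\Lambda_\bT$, where
$$\Lambda_\bT=\sum_l\Big\langle\psi_l(D)X_l,\ \psi_l(D)U_l+2\sum_{l'<l,\ l'\in L_-}\psi_{l'}(D)U_{l'}\Big\rangle.$$

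\begin{lemma}\label{le:tree}
$|\Lambda_\bT|\lesssim\ga^2|I_\bT|+\ga\int v_\bT$.
\end{lemma}

Lemmas \ref{le:count} and \ref{le:tree} give $\|F^m\|_2^2\lesssim\sum_k\delta2^k\int_{\{w>2^k\}}v$, which implies \eqref{eq:Fm}. So only Lemma \ref{le:tree} remains.

\subsection{Proof of the tree estimate}
Let $\Phi_l(x)=2^{-l}(1+2^{-l}|x|)^{-4}$. The kernels of $\psi_l(D)$ and $\psi_l^2(D)$ are $O(\Phi_l)$. Put
$$h_l=\sum_{l'\le l,\ l'\in L_-}|U_{l'}|.$$
Let $I\subset E_l$ be dyadic of length $2^l$, and let $d\in\Z$. Since $w\in A_1$ and $w_I\le2^{k+1}$, we have $\avg w_{I+d2^l}\lesssim(1+|d|)2^k$. Apply \eqref{eq:dens} once with $\xi=\xi_\bT$ and once with some $\xi\in(\om_l)_-$. This gives
\begin{equation}\label{eq:avg}
\avg{h_l+|U_l|}_{I+d2^l}\lesssim(1+|d|)\ga.
\end{equation}
In particular,
\begin{equation}\label{eq:sup}
\Phi_l*\big((h_l+|U_l|)1_{E_l}\big)(y)\lesssim\ga\Big(1+\frac{\operatorname{dist}(y,I_\bT)}{|I_\bT|}\Big)^{-3}.
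\end{equation}

\emph{Step 1: freezing the coarser multipliers.} For $l'<l$, the multiplier $\psi_l\cdot(\psi_{l'}-\psi_{l'}(\xi_\bT))$ has kernel $O(2^{l'-l}\Phi_l)$. So we may replace $\psi_{l'}(D)$ by the number $\psi_{l'}(\xi_\bT)$, with an error at most a constant times
$$\sum_{l'\in L_-}\sum_{l'<l\le l_0}2^{l'-l}\int(\Phi_l*|X_l|)|U_{l'}|\lesssim\ga\int\Big(1+\frac{\operatorname{dist}(y,I_\bT)}{|I_\bT|}\Big)^{-3}h_{l_0}(y)\,dy.$$
By \eqref{eq:avg} with $l=l_0$, this is $O(\ga^2|I_\bT|)$. We are left with
$$\sum_l\Big(\langle\psi_l^2(D)X_l,U_l\rangle+2\langle\psi_l(D)X_l,C_l\rangle\Big),\qquad C_l=\sum_{l'<l}\psi_{l'}(\xi_\bT)U_{l'}.$$
Note that $|C_l|\lesssim h_l$.

\emph{Step 2: localization.} Replace $U_l$ by $X_l$, and $C_l$ by $Y_l=C_l1_{E_l}$. By \eqref{eq:avg}, the error is at most a constant times
$$\ga^2\sum_l2^l\sum_{I\subset E_l,\ I'\not\subset E_l}\big(1+2^{-l}\operatorname{dist}(I,I')\big)^{-3}\lesssim\ga^2\sum_l2^l\,\#\partial E_l.$$
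Here $I,I'$ are dyadic of length $2^l$, and we used that a point of $\partial E_l$ lies between them.

The last sum is estimated by a standard count for convex trees (compare \cite{MTT}). Let $z\in\partial E_l$ be interior to $I_\bT$. Then $z$ is an endpoint of a dyadic interval $I'\subset I_\bT\setminus E_l$ of length $2^l$. This $I'$ lies in some $J\in\mathcal J(\bT)$, and $J$ is disjoint from $E_l$. So $z$ is an endpoint of $J$, and $|J|\ge2^l$. Consequently
$$\sum_l2^l\,\#\partial E_l\le4|I_\bT|+4\sum_{J\in\mathcal J(\bT)}|J|=8|I_\bT|.$$
It remains to bound
\begin{equation}\label{eq:main}
\sum_l\Big(\|\psi_l(D)X_l\|_2^2+2|\langle\psi_l(D)X_l,Y_l\rangle|\Big).
\end{equation}

\emph{Step 3: the scales $l\in L_-$.} By \eqref{eq:sup} and \eqref{eq:avg}, their contribution to \eqref{eq:main} is at most
$$C\ga\sum_{l\in L_-}\|X_l\|_1\le C\ga\int_{I_\bT}h_{l_0}\lesssim\ga^2|I_\bT|.$$

\emph{Step 4: the scales $l\in L_+$.} Now $\psi_l$ is supported in
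$$\Gamma_l=\{2^{-l-3}\le|\xi-\xi_\bT|\le2^{-l}\}.$$
For any finitely supported sequence of functions $u_l\in L^1\cap L^2$,
\begin{equation}\label{eq:abel}
\sum_l\int_{\Gamma_l}|\widehat{u_l}|^2\lesssim\sup_l\big\|\Phi_l*|u_l|\big\|_\infty\sum_l\|u_l-u_{l-1}\|_1.
\end{equation}
To see this, let $g_l(\xi)=\exp(-\pi4^l(\xi-\xi_\bT)^2)$. Then $g_l-g_{l+1}$ is nonnegative, and bounded below on $\Gamma_l$. Summation by parts gives
$$\sum_l\int(g_l-g_{l+1})|\widehat{u_l}|^2=\operatorname{Re}\sum_l\big\langle g_l(D)(u_l+u_{l-1}),\,u_l-u_{l-1}\big\rangle.$$
Since the kernel of $g_l(D)$ is $O(\Phi_l)$ and $\Phi_l\sim\Phi_{l-1}$, \eqref{eq:abel} follows.

We apply \eqref{eq:abel} twice. First, define for all $l$
$$Z_l(y)=1_{E_l}(y)\sum_{j:\ b_j(y)\in\om_{l+1},\ R_j(y)\ge2^{-l}}c_j(y).$$
If $l\in L_+$, then $\om_{l+1}=(\om_l)_+$ and $Z_l=X_l$. Any $j$ in the sum is active at $(y,\om_l)$. So $|Z_l|\le a_{\om_l}1_{E_l}$, and $\Phi_l*|Z_l|\lesssim\ga$. For fixed $y$ and $j$, the set of $l$ for which $j$ contributes is an interval of integers. Hence $\sum_l|Z_l-Z_{l-1}|\le2v_\bT$, and
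$$\sum_{l\in L_+}\int_{\Gamma_l}|\widehat{X_l}|^2\lesssim\ga\int v_\bT.$$

Second, by \eqref{eq:disj}, for each $y$ at most one $l'$ has $\psi_{l'}(\xi_\bT)U_{l'}(y)\ne0$. So $Y_l(y)$ equals $C_{l_0}(y)$ for $l$ in an interval of integers, and vanishes for all other $l$. Thus
$$\sum_l\|Y_l-Y_{l-1}\|_1\le2\int_{I_\bT}|C_{l_0}|\lesssim\ga|I_\bT|.$$
With \eqref{eq:sup}, this gives $\sum_l\int_{\Gamma_l}|\widehat{Y_l}|^2\lesssim\ga^2|I_\bT|$.

By Plancherel and Cauchy-Schwarz, the scales $l\in L_+$ contribute $O(\ga\int v_\bT+\ga^2|I_\bT|)$ to \eqref{eq:main}. This proves Lemma \ref{le:tree} and Proposition \ref{prop:step}. \qed

\section{Counterexamples}\label{sec:counter}

We prove Proposition \ref{prop:sharp}. The first two examples adapt the classical unbounded operator of type $S^0_{1,1}$, which is also used in \cite{St}. Let $f_0\ne0$ be a Schwartz function with $\widehat{f_0}$ supported in $\{|\xi|\le1/8\}$.

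\subsection{The exponents are sharp}
For a set $\Xi\subset\Z^n$ of $M$ points, let
$$\si(x,\xi)=\sum_{\eta\in\Xi}e^{-2\pi i\eta\cdot x}\chi(8(\xi-\eta)),\qquad f(x)=f_0(x)\sum_{\eta\in\Xi}e^{2\pi i\eta\cdot x}.$$
Then $H_1=1$, $H_qV_q\sim M$ and $T_\si f=Mf_0$. If $\Xi$ is a lacunary sequence on a coordinate axis, then $\|f\|_p\lesssim M^{1/2}$. If $\Xi=\{1,\dots,L\}^n$, then $\|f\|_p\lesssim M^{1/p'}$. This proves (a).

For $n=1$ we also have $N_\la f\ge M$ wherever $|f_0|>\la$. So the inequality in Theorem \ref{theo:3} forces $1/r\le\min(1/2,1/p')$.

\subsection{The sum in \eqref{eq:stef} cannot be relaxed}
For $j\ge1$ let $m_j=2^j$ and
$$\tau_j(\xi)=\frac1{m_j}\sum_{k=10m_j+1}^{11m_j}\big(\chi(2^{-k-m_j-2}\xi)-\chi(2^{-k}\xi)\big).$$
These functions have disjoint supports and values in $[0,1]$. Moreover, $\tau_j=1$ on the unit ball around $\eta_j=2^{11m_j+2}e_1$. Since $2^{ln/2}\|P_l(\chi(2^{-k}\cdot))\|_2\lesssim2^{-|l+k|}$, the sequence $(2^{ln/2}\|P_l\tau_j\|_2)_l$ has $\ell^s$ norm $O(m_j^{1/s-1})$. This is summable in $j$ when $s>1$.

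Hence $\si=\sum_je^{-2\pi i\eta_j\cdot x}\tau_j(\xi)$ has the regularity stated in (b). For $f=f_0\sum_{j\le M}e^{2\pi i\eta_j\cdot x}$ we have $\|f\|_p\lesssim M^{1/2}$, while $T_\si f=Mf_0$.

\subsection{The two suprema cannot be merged}
We use the example of \cite[Section 2]{OSTTW}. Let $\hat f=\chi(\cdot/N)$. For $1/N\le x\le1$, choose $M=\lfloor Nx\rfloor$ disjoint intervals $J_j\subset[0,N]$ of length $1/(2x)$. Then $|1_{J_j}(D)f(x)|=1/(\pi x)$. With suitable unimodular $c_j(x)$, the symbol $\si_x=M^{-1/2}\sum c_j(x)1_{J_j}$ satisfies $|T_\si f(x)|\gtrsim(N/x)^{1/2}$. Put $\si_x=0$ for all other $x$. The product of the supremum and the variation of $\si_x$ is $O(1)$, but $\|T_\si f\|_2^2\gtrsim\|f\|_2^2\log N$. This proves (c).

\section{Appendix}

\subsection{Oscillation on convex families of cubes}
We prove Lemma \ref{le:dec}(b). The argument is in the spirit of the approximation on dyadic rings in \cite{CDPX}. Let $n\ge2$, $d\mu=|D^n\tau|\,d\xi$, and
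$$o(Q)=\min_{\deg\pi<n}\avg{|\tau-\pi|}_Q,$$
where $\pi$ runs over polynomials. Then $o(Q)\le H$, and $o(Q)\lesssim\mu(Q)$ by the Poincar\'e inequality.

\begin{lemma}\label{le:ring}
Let $\cf$ be a finite family of cubes from one dyadic grid, with $N$ minimal elements. Assume that $\cf$ contains every cube of the grid lying between two of its members. Then
$$\sum_{Q\in\cf}o(Q)\lesssim\mu\Big(\bigcup\cf\Big)+N\max_{Q\in\cf}o(Q).$$
\end{lemma}

\begin{proof}
Choose $d=d(n)\ge2$ so large that $\int_{Q''}|\pi|\le\int_{Q'\setminus Q''}|\pi|$ whenever $\deg\pi<n$ and $Q''$ is a descendant of $Q'$ of generation $d-1$. Let $Q'$ be a child of $Q$, let $Q''\subset Q'$ be as above, and put $R=Q\setminus Q''$.

Since $n\ge2$, the interior of $R$ is a connected Lipschitz domain, with one of finitely many shapes. The Poincar\'e inequality gives a polynomial $\pi$ of degree less than $n$ with $\int_R|\tau-\pi|\lesssim|Q|\mu(R)$. If $\pi'$ is the minimizer for $Q'$, then
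$$\int_{Q''}|\tau-\pi|\le\int_{Q''}|\tau-\pi'|+\int_{Q'\setminus Q''}|\pi-\pi'|\le\int_{Q'}|\tau-\pi'|+\int_R|\tau-\pi|.$$
Therefore
\begin{equation}\label{eq:rec}
o(Q)\le2^{-n}o(Q')+C\mu(Q\setminus Q'').
\end{equation}

Call $Q\in\cf$ regular if it has exactly one descendant in $\cf$ in each of the next $d$ generations. At most $2N$ members of $\cf$ have no child or several children in $\cf$. So at most $2dN$ members are not regular. For regular $Q$, apply \eqref{eq:rec} with $Q',Q''\in\cf$.

The map $Q\mapsto Q'$ is injective. The rings $Q\setminus Q''$ overlap at most $d$ times, because any member of $\cf$ which is $d$ or more generations below $Q$ lies in $Q''$. Sum \eqref{eq:rec} over the regular cubes, add the remaining ones, and absorb the term $2^{-n}\sum o(Q')$.
\end{proof}

\subsection{Proof of Lemma \ref{le:dec}(b)}
In a given dyadic grid, let
$$\cf_0=\{Q:\mu(Q)>H\},\qquad\cf_i=\{Q:2^{-i}H<\mu(Q)\le2^{1-i}H\}\quad(i\ge1).$$
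The cubes of $\cf_i$ below any given size form a finite family as in Lemma \ref{le:ring}. Its minimal elements are disjoint, so $N\le2^iV/H$. Also $o(Q)\lesssim2^{-i}H$ on $\cf_i$. For $i\ge1$ the lemma also applies, with $N=1$, to the cubes of this family which contain a given point $\xi$. We conclude that
\begin{equation}\label{eq:osc}
\sum_{Q\in\cf_i}o(Q)\lesssim V\quad(i\ge0),\qquad\sum_{Q\in\cf_i,\ Q\ni\xi}o(Q)\lesssim2^{-i}H\quad(i\ge1).
\end{equation}

Take an orthogonal basis of compactly supported $C^{n+1}$ wavelets $\Psi_\iota$ which annihilate the polynomials of degree less than $n$ \cite{Da}. Normalize them in $L^\infty$, so that $\|\Psi_\iota\|_{\dot B^n_{1,1}}\lesssim1$, and expand $\tau=\sum c_\iota\Psi_\iota$ in $L^2$. The support of $\Psi_\iota$ lies in a cube $Q_\iota$ of comparable size from one of the $3^n$ standard shifted dyadic grids. Each cube is used $O(1)$ times, and $|c_\iota|\lesssim o(Q_\iota)$.

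Let $\tau^i$ be the sum of the terms for which $Q_\iota$ belongs to the family $\cf_i$ of its grid. Terms with $\mu(Q_\iota)=0$ vanish, so $\tau=\sum_i\tau^i$. By \eqref{eq:osc}, $\|\tau^i\|_{\dot B^n_{1,1}}\lesssim V$ for all $i$, and $\|\tau^i\|_\infty\lesssim2^{-i}H$ for $i\ge1$. Finally, $\tau^0=\tau-\sum_{i\ge1}\tau^i$ is $O(H)$. \qed

\end{document}
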